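\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\spinc}{\textnormal{spin}^{c}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\FSW}{\operatorname{FSW}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\p}{\mathrm{p}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}

\title[$\pi_j(\Ham)$ of a surface times a torus]
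{Family Seiberg--Witten invariants of elliptic surfaces and
$\pi_j(\Ham)$ of a surface times a torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be the product of a genus two surface and a two-torus of the same
area. We prove that $\pi_j(\Ham(M))$ has infinite rank for every $j\ge1$.
In particular, the Hamiltonian group of a closed aspherical symplectic
$4$-manifold can have an infinitely generated fundamental group. The same
holds for all non-resonant Kähler classes, and there are analogues in
every higher genus. The families are built from symplectic immersions of
the plane into the first cohomology of a surface. They are detected by
Kronheimer's invariant, taken with values in the homology of the Jacobian.
\end{abstract}
\maketitle

\section{Introduction}

For a closed symplectic manifold $(M,\omega)$, write
$\Ham(M,\omega)\subset\Symp(M,\omega)$ for the Hamiltonian and
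symplectomorphism groups, and $\Diff_0(M)$ for the identity component of
the diffeomorphism group. The Hamiltonian group of a surface of positive
genus is contractible. In dimension four its topology is understood for a
number of rational and ruled surfaces
\cite{Gromov1985,AbreuMcDuff,LalondePinsonnault}. For the product of two
spheres of equal area, Gromov showed that all of it comes from the two
factors.

Much less is known when $b^+>1$. The usual sources of Hamiltonian loops
are circle actions and blowups \cite{Kedra,McDuffBlowup,McDuffLoops}, and
there are $4$-manifolds for which the rank of $\pi_1(\Ham)$ exceeds any
given number \cite{Pedroza}. Neither source is available on an aspherical
manifold, whose Hamiltonian group does not even contain torsion
\cite{Polterovich}.

Denote by $\mathcal S_\omega$ the orbit of $\omega$ under $\Diff_0(M)$.
Moser's argument gives a fibration
\begin{equation}\label{eq:fibration}
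\Symp(M,\omega)\cap\Diff_0(M)\longrightarrow\Diff_0(M)
\xrightarrow{\ \p\ }\mathcal S_\omega .
\end{equation}
Kronheimer \cite{Kronheimer} detected spheres in $\mathcal S_\omega$ by
counting Seiberg--Witten solutions in families. Smirnov
\cite{Smirnov2022,Smirnov2023} combined this count with charge
conjugation to obtain infinitely generated groups of symplectic mapping
classes; see also \cite{Munoz}. Du \cite{Du} extended the method to higher
degrees. For $n$-point blowups of $K3$ surfaces and tori with non-resonant
Kähler class, he proved infinite generation of $\pi_j(\Symp)$ for even $j$
up to $2n$ and $2n-2$ respectively. All these families, like the elliptic
twists of \cite{ShevchishinSmirnov}, are attached to curves of negative
self-intersection. The families of forms on $T^4$ in \cite{LouZhang} come
from diffeomorphisms and give no classes in $\Symp$.

In this paper we show that a single product of two surfaces has infinite
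rank in all degrees at once.

\begin{introthm}\label{thm:A}
Let $C$ be a closed surface of genus two, and let $\omega$ be a product
form on $M=C\times T^2$ such that the area of $C$ is an integer multiple
of the area of $T^2$. Then $\pi_j(\Ham(M,\omega))$ has infinite rank for
every $j\ge1$.
\end{introthm}

We know of no earlier example in the literature of a closed symplectic
$4$-manifold for which $\pi_1(\Ham)$ is not finitely generated, nor of an
aspherical one for which it is nonzero.

Theorem~\ref{thm:A} is a special case of the following result. Let $C$
have genus $h\ge2$ and put $T=\R^2/\Z^2$. Call a symplectic form on
$C\times T$ \emph{standard} if it is $T$-invariant, induces the product
orientation, and gives the fibers $\{z\}\times T$ area $1$. By averaging,
every Kähler form on the product of a curve of genus $h$ and an elliptic
curve is isotopic to a multiple of a standard form. As in \cite{Du}, a
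class $\kappa$ is \emph{non-resonant} if $\kappa\cdot a\neq0$ for all
nonzero $a\in H^2(M;\Z)$.

\begin{introthm}\label{thm:B}
Let $\omega$ be a standard form on $M=C\times T$ whose class is integral
or non-resonant. For every $q\ge1$, the group
\[
\Ker\bigl(\pi_j(\Ham(M,\omega))\to\pi_j(\Diff_0(M))\bigr)
\]
has infinite rank whenever $j\ge1$ and
\[
j\in\{q(2h-2)-2,\ q(2h-2)-1,\ q(2h-2)\}.
\]
If the class of $\omega$ is rational, the same holds for infinitely
many $q$.
\end{introthm}

Here is an outline of the proof. Let $X=\Sigma\times T$ be a $q$-fold
cover of $M$, with $\Sigma$ of genus $g$, and let $K$ be its canonical
class. If $\delta$ is the class of a section of $X\to\Sigma$ with
nonpositive area, Kronheimer's construction gives homomorphisms
\[
Q_\delta:\pi_{2g-3+k}(\mathcal S_\omega)\longrightarrow H_k(\Jac(X);\Z).
\]
For infinitely many $\delta$, we construct a $(2g-3)$-sphere on which
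$Q_\delta=\pm q$. Moving this sphere by a circle in $T$, or by all of $T$,
gives spherical classes detected in $H_1$ and $H_2$ of the Jacobian. The
circle accounts for the odd degrees. (Circle actions have been combined
with parametrized curve counts before, on ruled surfaces \cite{Buse}.) The
conjugation argument of Smirnov and Du then shows that these classes span
a group of infinite rank modulo the image of $\p_*$.

The main new step is the construction of the first sphere, since
$\delta^2=0$ and there is no negative curve to contract. When the surfaces
$\Sigma\times\{w\}$ have area zero, the flux between them defines a map
$\Phi:\R^2\to H^1(\Sigma;\R)$. We show that a small multiple of any
symplectic immersion $\Phi$ that is linear up to a periodic term arises
in this way from a symplectic form. For $g\ge2$ such immersions are
flexible. Unfolding a single branch point gives a $(2g-3)$-sphere of them,
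and we prove that $Q_\delta$ computes the degree of its derivative.

\textbf{Section 2} describes the forms and almost complex structures that
we use. \textbf{Section 3} sets up the invariant and proves the degree
formula. \textbf{Section 4} builds the families and proves
Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Potentials, almost Kähler structures and holomorphic sections}

Let $\Sigma$ be a closed Riemann surface of genus $g\ge2$, with an area
form $\vol$ of total area $1$. Put $X=\Sigma\times T$ and write $w=x+iy$
for the coordinate on $T$. We use Poincaré duality without mention. Set
\[
F=[\{z\}\times T],\qquad \delta_0=[\Sigma\times\{0\}],\qquad K=(2g-2)F .
\]
Note that $b^+(X)=2g+1$. Let $V$ be the space of holomorphic $1$-forms on
$\Sigma$. Let $\mathcal H\cong H^1(\Sigma;\R)$ be the space of real
harmonic $1$-forms, with the symplectic pairing
$\Omega(a,a')=\int_\Sigma a'\wedge a$.

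\subsection{Symplectic forms defined by potentials}

\begin{defi}
A \emph{potential} is a smooth map $\theta:\R^2\to\Omega^1(\Sigma;\R)$
such that $\theta-x\xi_1-y\xi_2$ is $\Z^2$-periodic for some closed
$1$-forms $\xi_1,\xi_2$ on $\Sigma$. We identify potentials that differ by
a closed $1$-form independent of $w$, so that $T$ acts on potentials by
translation.
\end{defi}

For a potential $\theta$ and a $2$-form $\sigma$ on $\Sigma$, set
\[
\omega(\theta,\sigma)=dx\wedge dy+dx\wedge\theta_x+dy\wedge\theta_y
+d_\Sigma\theta+\sigma ,
\]
where subscripts denote partial derivatives. This form on $X$ is closed,
because its lift to $\Sigma\times\R^2$ is $dx\wedge dy+d\theta+\sigma$.
Its class is determined by
\[
m=([\xi_1],[\xi_2])\in H^1(\Sigma;\R)^2,\qquad
b=\int_\Sigma\sigma=[\omega(\theta,\sigma)]\cdot\delta_0 ,
\]
and we call it the class $(m,b)$. Completing the square gives
\begin{equation}\label{eq:square}
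\omega(\theta,\sigma)=(dx-\theta_y)\wedge(dy+\theta_x)+\nu,\qquad
\nu=\sigma+d_\Sigma\theta+\theta_y\wedge\theta_x .
\end{equation}
Call the pair $(\theta,\sigma)$ \emph{positive} if $\nu(w)$ is a positive
area form on $\Sigma$ for every $w$. By \eqref{eq:square},
$\omega(\theta,\sigma)$ is then symplectic. It is compatible with the
almost complex structure $J_\theta$ whose $(1,0)$-forms are spanned by
those of $\Sigma$ and by $dw+i(\theta_x+i\theta_y)$. The projection
$X\to\Sigma$ is $J_\theta$-holomorphic, and the graph of $f:\Sigma\to T$
is $J_\theta$-holomorphic exactly when
\begin{equation}\label{eq:CR}
\bar\partial f=\varepsilon_\theta(f),\qquad
\varepsilon_\theta=-i(\theta_x+i\theta_y)^{0,1}:T\to\Omega^{0,1}(\Sigma).
\end{equation}
The value of the right side at $z\in\Sigma$ is
$\varepsilon_\theta(f(z))_z$.

The standard forms are those given by positive pairs with
$\theta=x\xi_1+y\xi_2$. For these pairs $J_\theta$ is integrable, since
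$dw+i(\xi_1+i\xi_2)$ is closed.

\begin{lem}\label{lem:convex}
\begin{enumerate}
\item Cohomologous standard forms are joined by a path of standard forms
in the same class.
\item Every compact family of positive pairs with a fixed $m$ can be
contracted through positive pairs with the same $m$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), interpolate the triples $(\xi_1,\xi_2,\nu)$ linearly. For (2),
first add a large multiple of $\vol$ to $\sigma$, as in Thurston's
construction \cite{Thurston}. The linear homotopy to one member of the
resulting family then consists of positive pairs.
\end{proof}

\subsection{Small potentials}

Let $\Pi:\Omega^{0,1}(\Sigma)\to\overline V$ be the $L^2$ projection,
whose kernel is the image of $\bar\partial$. Define
\[
\Y=\{\theta\mid \Pi\varepsilon_\theta:T\to\overline V
\text{ is nowhere zero}\}.
\]

\begin{lem}\label{lem:small}
Let $(\theta,\theta',\sigma')$ range over a compact set, where
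$\theta\in\Y$, $\theta'$ is a potential and $\sigma'$ is a $2$-form on
$\Sigma$. For all sufficiently small $t>0$, the pair
$(t\theta+t^2\theta',\ \vol+t^2\sigma')$ is positive, and its almost
complex structure has no holomorphic subvariety in the class $\delta_0$.
\end{lem}

\begin{proof}
Positivity holds because $\nu=\vol+O(t)$.

Suppose there is such a subvariety. Since $\delta_0\cdot F=1$, it consists
of fibers and one component of degree one over $\Sigma$. That component is
the graph of a map $f$. Pairing with the classes $[dx]\cup a$ and
$[dy]\cup a$, for $a\in H^1(\Sigma)$, shows that $f$ is null-homotopic. So
$f=w_0+v$, where $v:\Sigma\to\C$ has mean zero.

The map $\varepsilon=t\varepsilon_\theta+t^2\varepsilon_{\theta'}$ and its
$w$-derivative are $O(t)$. Hence \eqref{eq:CR} gives $\|v\|_{L^2}=O(t)$.
Applying $\Pi$ to \eqref{eq:CR}, we get
\[
0=t\,\Pi\varepsilon_\theta(w_0)+O(t^2).
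\]
This is impossible for small $t$, as $|\Pi\varepsilon_\theta|$ is bounded
away from zero.
\end{proof}

For $\eta\in V$, the potential $\theta=\operatorname{Re}(w\eta)$ is fixed
by $T$ and has $\varepsilon_\theta\equiv-i\bar\eta$. Letting $\eta$ range
over the unit sphere defines $e:S^{2g-1}\to\Y$.

\begin{lem}\label{lem:Y}
The space $\Y$ is path connected. The map
$\theta\mapsto\Pi\varepsilon_\theta(0)$ induces a homomorphism
$\pi_{2g-1}(\Y)\to\pi_{2g-1}(\overline V\setminus0)\cong\Z$ with finite
kernel, which sends $e$ to a generator.
\end{lem}

\begin{proof}
Given a smooth map $u:T\to V$, Fourier series give $\Phi:\R^2\to V$ such
that $\partial\Phi/\partial w=u$ and $\Phi-w\int_Tu$ is periodic. The
potential $\operatorname{Re}\Phi$ has $\varepsilon=-i\bar u$. Thus the
linear map $\theta\mapsto\Pi\varepsilon_\theta$ has a continuous linear
section, and $\Y$ is weakly equivalent to
$\operatorname{Map}(T,S^{2g-1})$.

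This space is connected because $2g-1\ge3$. The fiber of evaluation at $0$
is the space of based maps. By the cell structure of $T$, its homotopy
group in degree $2g-1$ is built from subquotients of
$\pi_{2g}(S^{2g-1})^2$ and $\pi_{2g+1}(S^{2g-1})$, which are finite. The
last assertion is clear.
\end{proof}

The \emph{degree} of a map $\lambda:S^{2g-3}\to\Y$ is by definition the
degree of
\[
S^{2g-3}\times T\longrightarrow\overline V\setminus0\simeq S^{2g-1},
\qquad(c,w)\longmapsto\Pi\varepsilon_{\lambda(c)}(w).
\]

\subsection{Translates of spherical families}

Fix subtori $T^k\subset T$ of dimension $k=0,1,2$. If $Y$ is a $T$-space
and $a\in H_n(Y)$, let $a\times[T^k]\in H_{n+k}(Y)$ be the class swept out
by the action.

\begin{lem}\label{lem:spherical}
Let $Y$ be a path connected $T$-space with a fixed point, and let
$\lambda:S^n\to Y$ with $n\ge1$. Then $[\lambda]\times[T^k]$ lies in the
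image of the Hurewicz homomorphism.
\end{lem}

\begin{proof}
After a homotopy, $\lambda$ sends the base point $*$ to the fixed point.
The map $S^n\times T^k\to Y$ then factors through
\[
(S^n\times T^k)/(*\times T^k)\simeq S^n\vee(S^n\wedge T^k).
\]
This is a wedge of spheres, because the suspension of a torus is one.
\end{proof}

\section{Family Seiberg--Witten equations and Kronheimer's invariant}

\subsection{The invariant with values in the Jacobian}

Consider the space of pairs $(\omega,J)$ on $X$ with $\omega$ symplectic,
$[\omega]\cdot F>0$ and $J$ compatible with $\omega$. Let $\A$ be the path
component containing the product Kähler structures. It contains the
structures defined by all positive pairs, and its members have canonical
class $K$. For $0\ne\epsilon\in H^2(X;\Z)$, let $\A_\epsilon\subset\A$
consist of the pairs for which no $J$-holomorphic subvariety represents
$\epsilon$. It contains every pair with $[\omega]\cdot\epsilon\le0$.

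Let $\mathfrak s_\epsilon$ be the canonical $\spinc$ structure twisted by
$\epsilon$, and fix a homology orientation. Then
$c_1(\mathfrak s_\epsilon)=2\epsilon-K$, and the expected dimension is
$d(\epsilon)=\epsilon^2-K\cdot\epsilon$. With the conventions of
\cite{Du}, the equations for a metric $\mathbf g$ and a self-dual form
$\varpi$ are
\[
\mathcal D_A\Psi=0,\qquad F_A^+=\tfrac14\tau(\Psi\otimes\Psi^*)+i\varpi .
\]
Reducible solutions exist only when
$H^+_{\mathbf g}(\varpi)+2\pi H^+_{\mathbf g}(c_1)=0$, where
$H^+_{\mathbf g}$ is the projection to self-dual harmonic forms. For a
nonzero real class $a$ with $a^2\ge0$, put
\[
\Gamma(a)=\bigl\{(\mathbf g,\varpi)\bigm|
\bigl(H^+_{\mathbf g}(\varpi)+2\pi H^+_{\mathbf g}(c_1)\bigr)\cdot a>0\bigr\}.
\]
There are no reducibles over $\Gamma(a)$. Since $H^+_{\mathbf g}(a)$ never
vanishes, $\Gamma(a)$ is a bundle of half-spaces over the space of
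metrics, so it is contractible.

A pair $(\omega,J)\in\A$ determines Taubes' parameter
\[
\mathfrak T_\rho(\omega,J)=\bigl(\omega(\cdot,J\cdot),\
-iF^+_{A_0}-\rho\,\omega\bigr),
\]
where $A_0$ is the canonical connection on the anticanonical bundle. On a
compact subset of $\A$, it lies in $\Gamma(-F)$ for all large $\rho$. We
use two theorems of Taubes.
\begin{enumerate}
\item[(T1)] The Seiberg--Witten invariant of $\mathfrak s_K$ is $\pm1$
\cite{Taubes1994}.
\item[(T2)] Suppose that $(\omega_n,J_n)\to(\omega,J)$, that
$\rho_n\to\infty$, and that the equations for $\mathfrak s_\epsilon$ with
parameter $\mathfrak T_{\rho_n}(\omega_n,J_n)$ have solutions. Then a
$J$-holomorphic subvariety represents $\epsilon$
\cite[Theorem~1.3]{Taubes1996}.
\end{enumerate}
Taubes states (T2) for a fixed pair. His estimates are uniform on compact
families, and the theorem is used in this form in \cite{Smirnov2023,Du}.

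Let $\mathcal B^*$ be the space of irreducible configurations modulo
gauge, and put $\Jac=H^1(X;\R)/H^1(X;\Z)$. Fix a reference connection
$A_*$, and a space of $T$-invariant closed $3$-forms $\psi$ that maps
isomorphically to $H^3(X;\R)$. The functional
\[
\psi\longmapsto\frac1{4\pi i}\int_X(A-A_*)\wedge\psi
\]
defines a map $\AJ:\mathcal B^*\to\Jac$, which is an isomorphism on $H^1$.

\begin{defi}
Let $Z$ be a smooth singular $n$-cycle in $\A_\epsilon$, with $n\ge1$. By
(T2) there are no solutions over $\mathfrak T_\rho(Z)$ for all large
$\rho$. Choose a generic chain $W$ in $\Gamma(-F)$ with boundary
$\mathfrak T_\rho(Z)$. The solutions over $W$ form a compact oriented
cycle $\mathcal M_W$, and we set
\[
Q_\epsilon([Z])=\AJ_*[\mathcal M_W]\in H_{n+1+d(\epsilon)}(\Jac;\Z).
\]
\end{defi}

Two choices of $W$ cobound a generic chain, because $\Gamma(-F)$ is
contractible. There are no solutions over a homology in $\A_\epsilon$ for
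large $\rho$, and none appear when $\rho$ is increased. So $Q_\epsilon$ is
a well-defined homomorphism on $H_n(\A_\epsilon)$. We apply it to homotopy
classes through the Hurewicz map. When the target is $H_0$, it is the
invariant of \cite{Kronheimer}.

\subsection{Section classes and charge conjugation}

A \emph{section class} is the class $\delta$ of the graph of a smooth map
$\Sigma\to T$. It satisfies $\delta^2=0$ and $\delta\cdot F=1$, so
\[
d(\delta)=d(K-\delta)=2-2g .
\]

\begin{lem}\label{lem:noneffective}
For every section class $\delta$ we have $\A_{K-\delta}=\A$. Hence
$Q_{K-\delta}$ vanishes on every sphere that is null-homotopic in $\A$.
\end{lem}

\begin{proof}
Let $(\omega,J)\in\A$. By (T1) and (T2), a $J$-holomorphic subvariety
represents $K$. Suppose that an irreducible $J$-curve $D$ has
$K\cdot D<0$. By positivity of intersections, $D$ is a component of that
subvariety and $D^2<0$. The adjunction inequality then forces $D$ to be a
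sphere, which is impossible since $\pi_2(X)=0$. So $K$ is nonnegative on
every $J$-holomorphic subvariety, whereas $K\cdot(K-\delta)=2-2g<0$.
\end{proof}

Let $\omega$ be a standard form on $X$. The compatible almost complex
structures of a given form make up a contractible space. So a family in
$\mathcal S_\omega$ determines a family in $\A$, uniquely up to homotopy.

\begin{lem}\label{lem:conjugation}
Let $\delta$ be a section class with $[\omega]\cdot\delta\le0$, and let
$f\in\pi_n(\Diff_0(X))$ with $n\ge2$. Then
$Q_\delta(\p_*f)=\pm Q_{K-\delta}(\p_*f)$.
\end{lem}

\begin{proof}
We adapt the argument of \cite{Smirnov2023,Du}. Let $E\to S^{n+1}$ be the
bundle obtained by gluing $D_+\times X$ to $D_-\times X$ along $f$.

First we extend $\mathfrak s_\delta$ over $E$. On $S^n\times X$, the two
product $\spinc$ structures differ by a line bundle $L$ with
$2c_1(L)=\hat f^*c_1-\mathrm{pr}_X^*c_1$, where $\hat f(s,\cdot)=f_s$.
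This class vanishes on $*\times X$. It vanishes on $S^n\times*$ because
$\pi_n(X)=0$. The group $H^2(S^n\times X)=H^2(S^n)\oplus H^2(X)$ is
torsion free, so $L$ is trivial. Thus $\mathfrak s_\delta$ extends to a
vertical $\spinc$ structure $\mathcal L$ on $E$. Its conjugate
$\overline{\mathcal L}$ extends $\mathfrak s_{K-\delta}$.

Let $\mathcal B^*_E\to S^{n+1}$ be the bundle of configuration spaces. The
base is $2$-connected, so $H^1(\mathcal B^*_E)\to H^1(\mathcal B^*)$ is an
isomorphism. Hence $\AJ$ extends over $\mathcal B^*_E$, uniquely up to
homotopy. A generic family of parameters lying fiberwise in $\Gamma(a)$ now
defines a class $\FSW(\mathcal L,a)\in H_*(\Jac)$, independent of the
family; compare \cite{LiLiu}. A family in $\Gamma(a)$ also lies in
$\Gamma(a')$ for $a'$ near $a$. The nonzero classes of nonnegative square
form a connected set, since $b^+>1$. So $\FSW(\mathcal L,a)$ does not
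depend on $a$.

Choose the constant parameter $\mathfrak T_\rho(\omega,J)$ over $D_-$. For
large $\rho$ it has no solutions for either $\spinc$ structure, by the
area condition and Lemma~\ref{lem:noneffective}. Over $\partial D_+$ it
becomes $\mathfrak T_\rho(f_s^*\omega,f_s^*J)$. Extending it over $D_+$
within $\Gamma(-F)$ gives
\[
Q_\delta(\p_*f)=\FSW(\mathcal L,-F),\qquad
Q_{K-\delta}(\p_*f)=\FSW(\overline{\mathcal L},-F).
\]
Charge conjugation identifies the solutions for
$(\mathcal L,\mathbf g,\varpi)$ with those for
$(\overline{\mathcal L},\mathbf g,-\varpi)$. It changes the orientation by
an overall sign and acts by $-1$ on $H^1(\Jac)$. Therefore
\[
\FSW(\mathcal L,-F)=\pm\FSW(\overline{\mathcal L},F)
=\pm\FSW(\overline{\mathcal L},-F).\qedhere
\]
\end{proof}

\subsection{Translations, a Kähler family and the degree formula}

The torus acts on $\A_{\delta_0}$ by pullback. Define
\[
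o:T\to\Jac,\qquad o(v)=-[\iota_v(dx\wedge dy)] .
\]
This embeds $T$ as a direct factor, so $o_*[T^k]\neq0$ for $k=0,1,2$.

\begin{lem}\label{lem:product}
For $a\in H_{2g-3}(\A_{\delta_0})$, regard $Q_{\delta_0}(a)$ as an
integer. Then
\[
Q_{\delta_0}(a\times[T^k])=\pm Q_{\delta_0}(a)\;o_*[T^k].
\]
\end{lem}

\begin{proof}
Translations preserve $\Gamma(-F)$ and the isomorphism class of
$\mathfrak s_{\delta_0}$, and they commute with $\mathfrak T_\rho$. They
therefore act on gauge classes of solutions, covering their action on
parameters. Orientations are preserved since $T$ is connected. If $W$ is a
generic filling for $a$, then $W\times T^k$ is a transverse filling for
$a\times[T^k]$. Its moduli space is $\mathcal M_W\times T^k$.

It remains to compute $\AJ$ along an orbit. In the direction $v$, the
connection changes by $\iota_vF_A$ modulo exact forms. For an invariant
closed $3$-form $\psi$ we have
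\[
\int_X\iota_vF_A\wedge\psi=-\int_XF_A\wedge\iota_v\psi ,
\]
and $\iota_v\psi$ is closed. So $F_A$ may be replaced by the cohomologous
form $-2\pi i\,\bigl(2\,dx\wedge dy-(2g-2)\vol\bigr)$. It follows that
translation by $v$ changes $\AJ$ by $o(v)$.
\end{proof}

By Lemma~\ref{lem:small}, a compact family in $\Y$ gives a family
$(t\theta,\vol)$ in $\A_{\delta_0}$ for all small $t$. We thus obtain a
homomorphism $H_n(\Y)\to H_n(\A_{\delta_0})$ that commutes with
$\times[T^k]$. Its composite with $Q_{\delta_0}$ is again denoted by
$Q_{\delta_0}$.

\begin{lem}\label{lem:kahler}
$Q_{\delta_0}(e)=\pm o_*[T]$.
\end{lem}

\begin{proof}
Fill the sphere by the Kähler structures $(\operatorname{Re}(w\eta),\vol)$,
where $\eta$ lies in a small ball in $V$, and use their Taubes parameters.
For large $\rho$, solutions on a Kähler surface correspond bijectively to
effective divisors in the given class \cite{Witten,FriedmanMorgan}. By
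\eqref{eq:CR}, a divisor in the class $\delta_0$ is the graph of a
null-homotopic $f$ with $\bar\partial f=-i\bar\eta$. This forces $\eta=0$
and $f$ constant. So the moduli space is a single free $T$-orbit. By the
proof of Lemma~\ref{lem:product}, $\AJ$ restricts on it to a translate of
$o$.

We check regularity; compare \cite{Kronheimer,Du}. The parametrized
linearization has index $2g+d(\delta_0)=2$. It suffices to show that its
kernel modulo gauge has dimension at most $2$. Write the spinor as
$(\alpha,\beta)\in\Omega^0(L)\oplus\Omega^{0,2}(L)$, where
$c_1(L)=\delta_0$, and let $B$ be the connection on $L$. Up to positive
constants, the equations are
\[
\bar\partial_B\alpha+\bar\partial_B^*\beta=0,\qquad
F_B^{0,2}=\bar\alpha\beta,\qquad
i\Lambda F_B=\rho-|\alpha|^2+|\beta|^2 .
\]
A kernel element gives a path $(s\eta,B_s,\alpha_s,\beta_s)$ that solves
them up to $O(s^2)$. Here $\beta_0=0$, and $\alpha_0$ vanishes
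transversely along some $\Sigma\times\{w_0\}$.

All the complex structures are integrable. Applying $\bar\partial_{B_s}$ to
the first equation and using the second therefore gives
$(|\alpha_0|^2+\bar\partial\bar\partial^*)\dot\beta=0$. Hence
$\dot\beta=0$ and $\bar\partial_{B_s}\alpha_s=O(s^2)$. The zero set of
$\alpha_s$ is the graph of a map $w_0+sv+O(s^2)$, and it is holomorphic to
first order. This means that $\bar\partial v=-i\bar\eta$, so $\eta=0$ and
$v\in\C$ is constant.

If $v=0$, then $\dot\alpha=u\alpha_0$ and $\dot B^{0,1}=-\bar\partial u$
for a smooth function $u$. Indeed, $\dot B^{0,1}$ is locally
$\bar\partial$-exact, and after the corresponding complex gauge
transformation $\dot\alpha$ is holomorphic and vanishes on the divisor.
Modulo unitary gauge we may take $u$ real. The third equation then gives
$d^*du+c|\alpha_0|^2u=0$ with $c>0$, so $u=0$. Thus the kernel injects into
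$\C$.
\end{proof}

\begin{thm}\label{thm:degree}
For every map $\lambda:S^{2g-3}\to\Y$ we have
$Q_{\delta_0}(\lambda)=\pm\deg\lambda$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:spherical}, the class $[\lambda]\times[T]$ is spherical.
Its image under $\theta\mapsto\Pi\varepsilon_\theta(0)$ has degree
$\pm\deg\lambda$. By Lemma~\ref{lem:Y}, it equals $\pm(\deg\lambda)[e]$
modulo torsion. The homology of $\Jac$ is torsion free, so
Lemmas~\ref{lem:product} and~\ref{lem:kahler} give
\[
Q_{\delta_0}(\lambda)\,o_*[T]=\pm(\deg\lambda)\,o_*[T].\qedhere
\]
\end{proof}

\section{Families from symplectic immersions and the proofs of the main
theorems}

\subsection{Unfolding a branch point}

The following family is suggested by Gromov's $h$-principle for symplectic
immersions \cite{GromovPDR}. We construct it directly.

\begin{lem}\label{lem:immersions}
Let $R>0$. There is a smooth family of maps $\Phi_c:\C\to\C^g$,
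parametrized by a closed ball $D\subset\C^{g-1}$ about $0$, with the
following properties.
\begin{enumerate}
\item $\Phi_c$ equals $\ell(w)=(w,0,\dots,0)$ outside a compact subset of
$\{|w|<R\}$.
\item $\Phi_c$ pulls the standard symplectic form back to a positive area
form at every $(c,w)\ne(0,0)$.
\item The map $(c,w)\mapsto\partial_x\Phi_c(w)$ has a transverse zero at
$(0,0)$.
\item Some $\Phi_c$ with $c\in\partial D$ is joined to $\ell$ by a path of
symplectic immersions satisfying \textup{(1)}.
\end{enumerate}
\end{lem}

\begin{proof}
Write $w=re^{i\varphi}$. The map
$(f_1(r)e^{i\varphi},f_2(r)e^{2i\varphi},0,\dots,0)$ pulls the standard
form back to
\begin{equation}\label{eq:pullback}
\tfrac12\,(f_1^2+2f_2^2)'\,dr\wedge d\varphi .
\end{equation}
Choose a function $f$ with $f'>0$ for $r>0$, equal to $\sqrt2\,r^2$ near
$0$ and to $r$ for $r\ge R/2$. Choose $\vartheta(r)\in[0,\pi/2]$ equal to
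$\pi/2$ near $0$ and to $0$ for $r\ge R/2$. Put $f_1=f\cos\vartheta$ and
$\sqrt2f_2=f\sin\vartheta$. Let $\chi(r)\ge0$ be equal to $1$ on $[0,R/2]$
and supported in $[0,R)$. Set
\[
\Phi_c(w)=\bigl(f_1e^{i\varphi}+\chi c_1w,\ f_2e^{2i\varphi},\
\chi c_2w,\ \dots,\ \chi c_{g-1}w\bigr).
\]

Property (1) is clear. On a fixed disk about $0$ we have
$\Phi_c=(c_1w,w^2,c_2w,\dots,c_{g-1}w)$. This map is holomorphic with
derivative $(c_1,2w,c_2,\dots,c_{g-1})$, which proves (3), and proves (2)
on that disk. Outside the disk, (2) holds for $c=0$ by
\eqref{eq:pullback}. It therefore holds for all $c\in D$ if $D$ is small.

For (4), take $c=(c_1,0,\dots,0)$ with $c_1>0$. The function
$\tilde f_1=f_1+\chi c_1r$ is positive for $r>0$ and equals $c_1r$ near
$0$. Replace $(\tilde f_1,f_2)$ by
\[
\Bigl(\sqrt{(1-s)\tilde f_1^2+sr^2},\ \sqrt{1-s}\,f_2\Bigr),
\qquad0\le s\le1 .
\]
The resulting maps are holomorphic immersions near $0$. They are
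symplectic elsewhere by \eqref{eq:pullback}, and the last one is $\ell$.
\end{proof}

\subsection{Symplectic forms in a prescribed class}

Let $G\subset T$ be a finite subgroup that also acts on $\Sigma$,
preserving the complex structure and $\vol$. Let it act diagonally on $X$.
Call a pair $(\theta,\sigma)$ \emph{$G$-invariant} if
$\omega(\theta,\sigma)$ is.

\begin{thm}\label{thm:family}
Let $\xi_1,\xi_2$ be $G$-invariant closed $1$-forms on $\Sigma$ such that
$\xi_2\wedge\xi_1$ is nonnegative and not identically zero. Put
$m_*=([\xi_1],[\xi_2])$. Let $(m,b)$ be a $G$-invariant class sufficiently
close to $(m_*,0)$, with $b\le0$.

Then for $k=0,1,2$ there is a $(2g-3+k)$-sphere $\beta_k$ of $G$-invariant
positive pairs in the class $(m,b)$, based at a standard form, such that
\[
Q_{\delta_0}(\beta_k)=\pm|G|\,o_*[T^k]\ne0 .
\]
\end{thm}

\begin{proof}
Put $P_*=\xi_2\wedge\xi_1$ and $\mu_*=\int_\Sigma P_*>0$. Choose $N$ with
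$G\subset\frac1N\Z^2/\Z^2$, and let $R=1/(4N)$. Let $U\subset T$ be the
union of the disjoint open disks of radius $R$ about the points of $G$.

\emph{Step 1: an equivariant family of immersions.} Identify $\mathcal H$
with $\C^g$ real-linearly, so that $\Omega$ is $\mu_*$ times the standard
form and $x[\xi_1]+y[\xi_2]=\ell(w)$. For a map $\Phi$ satisfying
Lemma~\ref{lem:immersions}(1), define $\Xi:T\to\mathcal H$ by
\[
\Xi(\gamma+w)=\gamma_*\bigl(\Phi(w)-\ell(w)\bigr)
\qquad(\gamma\in G,\ |w|<R),
\]
and by $\Xi=0$ off $U$. The potential
\[
\theta^1=x\xi_1+y\xi_2+\Xi
\]
takes values in closed forms. Its harmonic part is $\hat\Phi=\ell+\Xi$.

Let $\Phi$ range over the compact set $\mathcal K$ formed by the sphere
$\{\Phi_c\}_{c\in\partial D}$ and the path in
Lemma~\ref{lem:immersions}(4). Since $G$ preserves $\Omega$ and fixes
$m_*$, the function
\[
\mu(w)=\Omega(\hat\Phi_x,\hat\Phi_y)=\int_\Sigma\theta^1_y\wedge\theta^1_x
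\]
is positive everywhere.

Under the isomorphism $\mathcal H\to\overline V$, $a\mapsto-ia^{0,1}$, the
map $\Pi\varepsilon_{\theta^1}$ corresponds to $\hat\Phi_x+*\hat\Phi_y$.
We have
\[
\langle\hat\Phi_x,\ \hat\Phi_x+*\hat\Phi_y\rangle_{L^2}
=\|\hat\Phi_x\|^2+\mu(w)>0 .
\]
So $\theta^1\in\Y$, and $\Pi\varepsilon_{\theta^1}$ is linearly homotopic
to $\hat\Phi_x$ through nowhere vanishing maps. On $D\times T$, the map
$\hat\Phi_x$ vanishes exactly at the points $(0,\gamma)$ with
$\gamma\in G$. These zeros are transverse. They have the same sign, because
each $\gamma_*$ has determinant one. Hence the sphere of potentials
$\theta^1$ parametrized by $\partial D$ has degree $\pm|G|$.

\emph{Step 2: forms in the class $(tm_*,0)$.} For each $w$, let $\zeta(w)$
be the coexact $1$-form on $\Sigma$ with
\[
d_\Sigma\zeta(w)=\bigl(\mu(w)\vol-\theta^1_y\wedge\theta^1_x\bigr)
-\bigl(\mu_*\vol-P_*\bigr).
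\]
It exists because the right side has integral zero. It is $G$-equivariant
and has compact support in $U$. For $0<t<1$ set
\begin{equation}\label{eq:thin}
\theta=t\theta^1+t^2\zeta,\qquad\sigma=t^2(\mu_*\vol-P_*).
\end{equation}
By \eqref{eq:square},
\[
\nu=t^2\mu(w)\vol+O(t^3).
\]
Fix $t$ so small that these pairs are positive for all
$\Phi\in\mathcal K$, and that Lemma~\ref{lem:small} applies to the triples
$(\theta^1,s\zeta,s(\mu_*\vol-P_*))$ for $0\le s\le1$. The pairs
\eqref{eq:thin} are $G$-invariant and have class $(tm_*,0)$, so they lie
in $\A_{\delta_0}$.

Adding $s\,\vol$ to $\sigma$, for $0\le s\le1$, does not change
$J_\theta$. After that, Lemma~\ref{lem:small} lets us remove the terms of
order $t^2$. This is a homotopy within $\A_{\delta_0}$ to the pairs
$(t\theta^1,\vol)$. By Theorem~\ref{thm:degree}, the sphere of pairs
\eqref{eq:thin} has $Q_{\delta_0}=\pm|G|$.

\emph{Step 3: forms in the class $(m_*,0)$.} Choose a smooth function
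$\phi:\R\to\R$ with $\phi(x+1)=\phi(x)+1$, whose derivative is
nonnegative, has period $1/N$ and vanishes on $[-R,R]$. Add
\[
s\bigl(\phi(x)\xi_1+\phi(y)\xi_2\bigr),\qquad0\le s\le1-t,
\]
to the potential in \eqref{eq:thin}. The form is unchanged over $U$. Off
$U$ we get
\begin{equation}\label{eq:outside}
\nu=t^2(\mu_*\vol-P_*)+\bigl(t+s\phi'(x)\bigr)\bigl(t+s\phi'(y)\bigr)P_*
\ \ge\ t^2\mu_*\vol ,
\end{equation}
since $P_*\ge0$. So the pairs remain positive and $G$-invariant. Their
class is $((t+s)m_*,0)$, so they remain in $\A_{\delta_0}$. At $s=1-t$ we
obtain a sphere $\lambda$ in the class $(m_*,0)$ with
$Q_{\delta_0}(\lambda)=\pm|G|$.

The path in $\mathcal K$ joins $\lambda$ to the pair built from
$\Phi=\ell$. For that pair, \eqref{eq:outside} holds on all of $T$. It
continues to hold as $\phi$ is deformed linearly to the identity. Hence
$\lambda$ is joined to a standard form through $G$-invariant positive pairs
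in the class $(m_*,0)$.

\emph{Step 4: nearby classes and translation.} Let $\xi_1',\xi_2'$ be the
harmonic forms representing $m-m_*$. Add $(x\xi_1'+y\xi_2',\ b\,\vol)$ to
every pair in the sphere and the path of Step 3. Positivity is an open
condition, so it persists along the linear homotopy when $(m,b)$ is close
to $(m_*,0)$. Since $b\le0$, this homotopy stays in $\A_{\delta_0}$.

We now have a sphere with $Q_{\delta_0}=\pm|G|$ in a path component of the
space of $G$-invariant positive pairs of class $(m,b)$. That component
contains a standard form, so it is a $T$-space with a fixed point.
Lemmas~\ref{lem:spherical} and~\ref{lem:product} give the spheres
$\beta_k$.
\end{proof}

\subsection{Multisections and the proofs of Theorems~\ref{thm:A}
and~\ref{thm:B}}

Let $\omega$ be a standard form on $M=C\times T$, in the class $(m,b)$.
Write $\Omega_C(m)=\int_Cm_2\cup m_1$. By \eqref{eq:square}, the volume of
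$\omega$ is $\mu=b+\Omega_C(m)>0$.

Let $v=(v_1,v_2)\in H^1(C;\Q)^2$, represented by closed forms. The periods
of $(v_2,-v_1)$ generate a finite subgroup $G\subset T$. We call $q=|G|$
the \emph{order} of $v$. Let $\pi:\Sigma\to C$ be the associated connected
$G$-cover, so that $2g-2=q(2h-2)$. It depends only on $v$ modulo integral
classes. There is a map $u:\Sigma\to T$ with $du=\pi^*(v_2,-v_1)$ and
$u(\gamma z)=u(z)+\gamma$.

Put $X=\Sigma\times T$, and use a tilde for pullback by
$\pi\times\mathrm{id}$. The shear $S(z,w)=(z,w-u(z))$ preserves $F$ and
$\A$, and carries $\delta_0$ to a section class $\delta_v$. Different $v$
with the same cover give different classes $\delta_v$. The covering
$(\pi\times\mathrm{id})\circ S$ is the quotient by the diagonal action of
$G$. By \eqref{eq:square}, $S^*\tilde\omega$ is a standard form in the
class
\begin{equation}\label{eq:sheared}
\Bigl(\pi^*(m+v),\ q\bigl(\mu-\Omega_C(m+v)\bigr)\Bigr).
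\end{equation}

Let $\A'\subset\A$ consist of the pairs whose class lies in
$[\tilde\omega]+\R F$. Define
\[
\Lambda_n=\Ker\bigl(\pi_n(\mathcal S_\omega)\to\pi_n(\A'),\
\beta\mapsto\tilde\beta\bigr).
\]
Call $v$ \emph{good} for $\omega$ if $[\tilde\omega]\cdot\delta_v\le0$ and,
for each $n\in\{2g-3,2g-2,2g-1\}$, some $\beta\in\Lambda_n$ has
$Q_{\delta_v}(\tilde\beta)\ne0$.

If Theorem~\ref{thm:family} applies to the class \eqref{eq:sheared}, then
$v$ is good. Indeed, the spheres $\beta_k$ descend to $M$. They lie in
$\mathcal S_\omega$ by Lemma~\ref{lem:convex}(1), applied on $M$. They
belong to $\Lambda_n$ by Lemma~\ref{lem:convex}(2).

\begin{lem}\label{lem:criterion}
If there are infinitely many good $v$ of order $q$, then the conclusion of
Theorem~\ref{thm:B} holds for $q$.
\end{lem}

\begin{proof}
The surface $C$ has finitely many covers of degree $q$. So there is an
infinite set $\Delta$ of good $v$ with the same cover. Let $j\ge1$ be one
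of the three degrees in Theorem~\ref{thm:B}, and put $n=j+1$. Then $n\ge2$
and $n\in\{2g-3,2g-2,2g-1\}$.

Given $\beta\in\Lambda_n$, choose a null-homotopy of $\tilde\beta$ in
$\A'$. Along it the areas of the classes $\delta_v$, $v\in\Delta$, have a
common upper bound, because $[\tilde\omega]\cdot\delta_v\le0$ and
$F\cdot\delta_v=1$. In a compact family of almost Kähler structures,
holomorphic subvarieties of bounded area represent only finitely many
classes. For all but finitely many $v$, the null-homotopy therefore lies
in $\A_{\delta_v}$, and $Q_{\delta_v}(\tilde\beta)=0$. We obtain a
homomorphism
\[
Q:\Lambda_n\longrightarrow\bigoplus_{v\in\Delta}H_{n+3-2g}(\Jac;\Z),
\qquad\beta\longmapsto\bigl(Q_{\delta_v}(\tilde\beta)\bigr)_v .
\]
A subgroup of finite rank in this direct sum of free abelian groups is
supported on finitely many summands. Every component of $Q$ is nonzero, so
the image of $Q$ has infinite rank.

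Suppose that $\beta=\p_*f$ belongs to $\Lambda_n$. Since $n\ge2$, the
sphere $f$ lifts to $\Diff_0(X)$. Lemmas~\ref{lem:conjugation}
and~\ref{lem:noneffective} give
\[
Q_{\delta_v}(\tilde\beta)=\pm Q_{K-\delta_v}(\tilde\beta)=0
\qquad(v\in\Delta).
\]
Hence $\Lambda_n/(\Lambda_n\cap\operatorname{Im}\p_*)$ has infinite rank.
By the exact sequence of \eqref{eq:fibration}, this quotient embeds in
\[
\Ker\bigl(\pi_j(\Symp(M,\omega))\to\pi_j(\Diff_0(M))\bigr).
\]

Finally, $\pi_j(\Ham)=\pi_j(\Symp)$ for $j\ge2$, and $\pi_1(\Ham)$ is the
kernel of the flux homomorphism on $\pi_1(\Symp)$
\cite[Chapter~10]{McDuffSalamon}. The flux of a loop records the areas of
the tori that it sweeps out, so it vanishes when the loop is smoothly
contractible. The kernel above is therefore the one in
Theorem~\ref{thm:B}.
\end{proof}

For non-resonant classes we need one more fact.

\begin{lem}\label{lem:dense}
If $[\omega]$ is non-resonant, then the orbit of $m$ under the mapping
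class group of $C$ is dense in $\bigl(H^1(C;\R)/H^1(C;\Z)\bigr)^2$.
\end{lem}

\begin{proof}
Take Dehn twists along $2h$ curves that form a basis of homology. They act
on $H^1(C)$ by $1+E_i$, where $E_i^2=0$ and the images of the $E_i$ span.
For $l\ge1$ put
\[
m(l)=\prod_{i=1}^{2h}\bigl(1+l^{2^{i-1}}E_i\bigr)\,m ,
\]
which lies in the orbit of $m$.

Let $\chi$ be a nonzero integral functional on $H^1(C)^2$. Then
$\chi(m(l))$ is a polynomial in $l$, and the coefficient of $l^{2^{i-1}}$
is $\chi(E_im)$. For some $i$ the integral functional $\chi\circ E_i$ is
nonzero. The periods of $m$, together with $[\omega]\cdot F=1$, are
linearly independent over $\Q$ by non-resonance. So this coefficient is
irrational. By Weyl's theorem and Weyl's criterion \cite{Weyl}, the
sequence $m(l)$ is equidistributed in the torus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Collapsing the complement of a one-holed torus gives a smooth degree one
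map from $C$ to a torus, with nonnegative Jacobian. Pulling back the
coordinate $1$-forms, we get closed forms $\alpha_1,\alpha_2$ with
$\alpha_2\wedge\alpha_1\ge0$ and $\int_C\alpha_2\wedge\alpha_1=1$. Their
classes $a_1,a_2$ are integral. For $N\ge1$ and $l\in\Z$ put
\[
m_{N,l}=\bigl(a_1/N,\ N\mu\,a_2+l\,a_1\bigr).
\]
The corresponding combinations $\xi_1,\xi_2$ of $\alpha_1,\alpha_2$
satisfy $\xi_2\wedge\xi_1=\mu\,\alpha_2\wedge\alpha_1$. Thus
$\Omega_C(m_{N,l})=\mu$, and $\pi^*m_{N,l}$ can serve as $m_*$ in
Theorem~\ref{thm:family} on any of our covers.

Suppose first that $[\omega]$ is rational. Then $v=m_{N,l}-m$ is rational,
and \eqref{eq:sheared} is the class $(\pi^*m_{N,l},0)$. So $v$ is good. Its
order does not depend on $l$, and tends to infinity with $N$. If $[\omega]$
is integral, then so are $m$ and $\mu$, and the order is exactly $N$.
Letting $l$ vary and applying Lemma~\ref{lem:criterion} proves the theorem
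in the rational and integral cases.

Now suppose that $[\omega]$ is non-resonant, and fix $q\ge1$. Let
$v_0=(a_1/q,0)$. Apply Theorem~\ref{thm:family} on the cover associated
with $v_0$, taking $m_*=\pi^*m_{1,0}$. In view of \eqref{eq:sheared}, there
is a nonempty open set
\[
\mathcal W\subset\{\Omega_C>\mu\}\subset H^1(C;\R)^2
\]
with the following property. If $\omega'$ is a standard form of volume
$\mu$ in a class $(m',b')$, and $v'\in v_0+H^1(C;\Z)^2$ satisfies
$m'+v'\in\mathcal W$, then $v'$ is good for $\omega'$.

Take $\omega'=(f\times\mathrm{id})^*\omega$, where $f$ is an orientation
preserving diffeomorphism of $C$. By Lemma~\ref{lem:dense}, the points
$f^*m+v'$ that lie in $\mathcal W$ are dense in $\mathcal W$. For each of
them, $v=(f^*)^{-1}v'$ has order $q$ and is good for $\omega$. The numbers
\[
\Omega_C(m+v)=\Omega_C(f^*m+v')
\]
take infinitely many values, so infinitely many $v$ occur.
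Lemma~\ref{lem:criterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
After rescaling, $\omega$ is a standard form with integral class. For
$h=2$ the degrees in Theorem~\ref{thm:B} are $2q-2$, $2q-1$ and $2q$. As
$q$ varies, they include every positive integer.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:family} allows the section only a small negative area.
This is the reason for the arithmetic hypotheses in Theorem~\ref{thm:B},
and we do not know whether they can be removed. The argument says nothing
about $T^4$: when $g=1$ a symplectic immersion $\R^2\to H^1(\Sigma;\R)$ is
a local diffeomorphism, and Lemma~\ref{lem:immersions} has no analogue.
\end{rmk}

\end{document}
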